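\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hs}{\mathbb{H}}
\newcommand{\fol}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Lb}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{obs}{Remark}

\begin{document}

\title[Periodic flows in complex codimension two]{Finite orbits and unstable periodic flows in complex codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Transversely holomorphic foliations of complex codimension one with compact leaves have finite holonomy, as a consequence of the theorem of Mattei and Moussu. It is shown that this fails in the next case: the sphere $S^5$ carries a transversely holomorphic flow whose orbits are all closed and have unbounded lengths. Conversely, on any closed $5$-manifold, such a flow must contain a divisor with the numerical invariants of an elliptic fibre and with non-zero Euler number.
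\end{abstract}

\maketitle

\section{Introduction}

The topological criterion for integrability of Mattei and Moussu \cite{MM} rests on one dynamical fact: an element of $\Diff(\C,0)$ with finite orbits has finite order. Rebelo and Reis \cite{RR} asked what is left of this fact in higher dimensions. They showed that it persists when the fixed points of the iterates are isolated, and that it fails otherwise, even for holonomy maps of Siegel singularities. They also proved a solvability theorem for subgroups of $\Diff(\C^2,0)$. It is now known, in every dimension, that a finitely generated group with finite orbits is virtually solvable \cite{Ri1} and has a subgroup of finite index fixing a curve pointwise \cite{LR}, \cite{Ri2}.

The local counterexamples, of which $(x,y)\mapsto(x+y,y)$ is the simplest, have finite orbits because points escape from the domain. One may therefore hope to recover the conclusion of Mattei and Moussu when escape is impossible, that is, for a foliation of a closed manifold all of whose leaves are compact. In that setting, finiteness of all holonomy groups is equivalent to a uniform bound on the volumes of the leaves, and to the leaf space being Hausdorff \cite{Ep2}. The question is thus the transversely holomorphic case of the {\it periodic orbit conjecture}.

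Without a transverse structure, the conjecture holds for flows on $3$-manifolds \cite{Ep1} and, more generally, in real codimension two \cite{EMS}, \cite{Vo}. It fails in higher codimension, by examples of Sullivan and Thurston \cite{Su} and of Epstein and Vogt \cite{EV}. On the complex side, it holds for holomorphic foliations of K\"ahler manifolds \cite{EMS}, \cite{Pe} and for holomorphic vector fields on compact complex manifolds, see \cite{Ho}. M\"uller's unstable holomorphic flow \cite{Mu} lives on a non-compact manifold. The recent papers \cite{Ri2} and \cite{GS} study holomorphic foliations with this conjecture in view, the second one in codimension two.

This paper deals with the original setting of the conjecture, that of flows. Here a {\it flow} is a smooth oriented foliation of real dimension one, and it is {\it periodic} if all its leaves are circles. Transversely holomorphic flows on closed $3$-manifolds were classified by Brunella and Ghys \cite{Br}, \cite{Gh}. Our main result is that the conjecture fails in the next dimension, and on the simplest manifold.

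\vspace{0.2cm}

\noindent {\bf Theorem~A}. {\sl The sphere $S^5$ carries a periodic transversely holomorphic flow whose leaves have unbounded lengths. The leaves with infinite holonomy fill the link $N$ of the cone over a smooth plane cubic. On $S^5\setminus N$, the flow is isomorphic, together with its transverse holomorphic structure, to the Hopf fibration.}

\vspace{0.2cm}

\noindent {\bf Remark}. Dimension~$5$ and complex codimension~$2$ are the smallest possible. Products with projective spaces give simply connected examples in every complex codimension at least~$2$.

\vspace{0.2cm}

Theorem~A is an instance of a surgery that applies to any elliptic curve of positive self-intersection.

\vspace{0.2cm}

\noindent {\bf Theorem~B}. {\sl Let $\Lb$ be a holomorphic line bundle on a compact complex surface $S$. Suppose that a section of $\Lb^d$, $d\ge1$, has as divisor a smooth connected curve $E$ of genus one with $E\cdot E>0$. Let $\pi:M\to S$ be the circle bundle of $\Lb^{-1}$ and set $N=\pi^{-1}(E)$. Then there is a diffeomorphism $\Xi$ of $M\setminus N$, equal to the identity outside a given neighborhood of $N$, such that the transversely holomorphic flow defined by $\pi\circ\Xi$ extends to a periodic transversely holomorphic flow on $M$. The leaves in $N$ are the fibres of $\pi$, and their holonomy is smoothly conjugate to $(x,y)\mapsto(x+y,y)$. The lengths of the other leaves tend to infinity as they approach $N$.}

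\vspace{0.2cm}

These flows are of class $C^\infty$. A simpler version of the construction gives an analytic one, which shows that compactness of all leaves does not yield even one first integral.

\vspace{0.2cm}

\noindent {\bf Complement to Theorem~B}. {\sl There is a real-analytic periodic transversely holomorphic flow on a closed connected $5$-manifold whose leaves have unbounded lengths and which has no non-constant meromorphic first integral. Some of its leaves have holonomy holomorphically conjugate to $(x,y)\mapsto(x+y,y)$.}

\vspace{0.2cm}

The way in which the long leaves close up is Thurston's \cite{Su}: in the Heisenberg group, a slow motion around a large circle cancels a drift along the centre. The use of the cubic to build a foliation of $S^5$ goes back to Lawson \cite{La}. What is new is the transverse holomorphic structure. It comes from the action of the Heisenberg group on the {\it exterior} of the complex ball, near a line tangent to the ball.

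Elliptic curves do not appear by accident. In Section~4 we define the {\it unstable hypersurfaces} of a periodic transversely holomorphic flow on a closed $5$-manifold. These are compact unions of leaves of bounded length and infinite holonomy which are Seifert fibred over an irreducible complex curve. Such a hypersurface $V$ is {\it quasi-unipotent} if the eigenvalues of its holonomy maps are roots of unity. It then has an Euler number $e\cdot V$, a degree $\K\cdot V$ for the transverse canonical bundle $\K$, and intersection numbers with other such hypersurfaces.

\vspace{0.2cm}

\noindent {\bf Theorem~C}. {\sl Let $\fol$ be a periodic transversely holomorphic flow on a closed connected $5$-manifold, with leaves of unbounded lengths. Then there are quasi-unipotent unstable hypersurfaces $V_1,\dots,V_r$ and integers $d_i$ such that $D=\sum d_iV_i$ satisfies
$$
V_j\cdot D=0\quad(1\le j\le r),\qquad \K\cdot D=0,\qquad e\cdot D\neq0 .
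$$
If, moreover, the fixed set of every holonomy germ is smooth, then one can take $r=1$, and $V_1$ is a closed $3$-manifold with Nil geometry.}

\vspace{0.2cm}

In other words, Epstein's theorem extends to complex codimension two as soon as no such divisor is present. The proof combines the closed forms of \cite{EMS} with Sierpi\'nski's theorem on continua, which was applied to finite orbits in \cite{LR}. Closed forms positive on the leaves need not exist near the unstable leaves, so we construct them on an auxiliary torus bundle.

Two limitations should be stated. Our examples are holomorphic only in the transverse direction, so they do not decide the case of holomorphic foliations of codimension two considered in \cite{GS}. Also, Theorem~C is a necessary condition and not a classification. In particular, we do not prove that the $d_i$ have the same sign.

The paper is organized as follows. Section~2 describes an explicit model and proves the Complement. In Section~3 the model is inserted into a circle bundle, which gives Theorems~A and~B. Section~4 studies families of leaves of bounded length, and Theorem~C is proved in Section~5. The proofs in the last two sections are independent of the construction.

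\section{A model flow and the complement to Theorem~B}

A transversely holomorphic flow on a $5$-manifold $M$ is given by smooth local submersions to $\C^2$ which differ by biholomorphisms. It is determined by the rank-two bundle $\A\subset T^*M\otimes\C$ spanned by the differentials of their components. We shall use the following case of Nirenberg's complex Frobenius theorem \cite{Ni}.

\begin{theorem}\label{nirenberg}
Let $\A\subset T^*M\otimes\C$ be a smooth subbundle of rank two with $\A\cap\overline{\A}=0$. Suppose that its local frames $\theta_1,\theta_2$ satisfy $d\theta_j\wedge\theta_1\wedge\theta_2=0$ for $j=1,2$. Then $\A$ is locally spanned by the differentials of two smooth complex functions. Hence it defines a transversely holomorphic foliation.
\end{theorem}

\subsection{The Heisenberg group}

Let $\Hs=\C\times\R$, with the product
$$
(a,s)(b,r)=\bigl(a+b,\;s+r-2\im(\bar ab)\bigr).
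$$
This group acts on $\C^2$ by the complex affine maps
\begin{equation}\label{action}
(a,s)\cdot(z,w)=\bigl(z+2i\bar aw+i|a|^2+s,\;w+a\bigr).
\end{equation}
The action preserves $\rho(z,w)=\im z-|w|^2$, is simply transitive on each level of $\rho$, and commutes with all translations of $z$.

We consider cocompact lattices $\Gamma\subset\Hs$ that meet the centre in $\{0\}\times\Z$. They arise from negative line bundles on elliptic curves.

\begin{lemma}\label{AH}
Let $Y\to E$ be a holomorphic line bundle of negative degree on a curve of genus one. The complement of the zero section is isomorphic to $\Gamma\backslash\C^2$ for such a lattice $\Gamma$. Multiplication by $e^{2\pi i\tau}$ corresponds to $z\mapsto z+\tau$, and $e^{-2\pi\rho}$ is a Hermitian norm on $Y$.
\end{lemma}

\begin{proof}
By the Appell--Humbert theorem \cite{Mum}, $E=\C/\Lambda$ and $Y$ is the quotient of $\C\times\C$ by the maps
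$$
(q,w)\longmapsto\bigl(\chi(a)\,e^{-\pi\kappa(\bar aw+|a|^2/2)}\,q,\;w+a\bigr),\qquad a\in\Lambda,
$$
where $|\chi(a)|=1$ and $\kappa>0$. Rescale $w$ so that $\kappa=4$, and put $q=e^{2\pi iz}$. The lifts of these maps are the transformations \eqref{action} with $a\in\Lambda$ and $e^{2\pi is}=\chi(a)$. They form the group $\Gamma$. Finally, $e^{-2\pi\rho}=|q|e^{2\pi|w|^2}$ is $\Gamma$-invariant.
\end{proof}

\subsection{The model}

Set $N=\Gamma\backslash\Hs$ and fix $c\ge0$. On $\Hs\times\C$, with coordinates $(a,s,t)$, consider the real vector field
\begin{equation}\label{field}
X_c:\qquad \dot a=i\bar t,\qquad \dot s=-2-2\re(at)+c|t|^2,\qquad \dot t=i|t|^2t .
\end{equation}
It has no zeros. For fixed $t$, its component along $\Hs$ is the left-invariant field with value $(i\bar t,-2+c|t|^2)$ at the identity. Hence $X_c$ descends to $N\times\C$.

For $t\ne0$, define
\begin{equation}\label{zetaw}
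\zeta=\frac{2i\bar a}{t}+i|a|^2+s+ic\log t,\qquad w=a+\frac1t .
\end{equation}
Equivalently, $(\zeta,w)=(a,s)\cdot(ic\log t,1/t)$. For $|at|<1$, define
\begin{equation}\label{xy}
x=\frac{2i\bar a+(i|a|^2+s)t+ict\log(1+at)}{1+at},\qquad y=\frac{t}{1+at}.
\end{equation}
Where both pairs are defined, and for suitable branches of the logarithm,
\begin{equation}\label{change}
x=\frac{\zeta+ic\log w}{w},\qquad y=\frac1w .
\end{equation}

\begin{prop}\label{model}
The maps $(\zeta,w)$, for $t\neq0$, and $(x,y)$, near $t=0$, define a real-analytic transverse holomorphic structure for the flow of $X_c$ on $N\times\C$. Moreover:
\begin{enumerate}
\item The leaves in $\{t=0\}$ are the orbits of the centre. Their holonomy group is generated by $(x,y)\mapsto(x+y,y)$.
\item If $c=0$, the other orbits are closed, of period $2\pi/|t|^2$. If $c=1/(2\pi d)$ with $d$ a positive integer, they are closed, of period $2\pi d/|t|^2$.
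\end{enumerate}
\end{prop}

\begin{proof}
Since $\dot t/t^2=i\bar t$, we have $\dot w=0$. Differentiating the four terms of $\zeta$ gives
$$
\dot\zeta=(2+2\bar a\bar t)-2i\im(\bar a\bar t)+\bigl(-2-2\re(at)+c|t|^2\bigr)-c|t|^2=0 .
$$
By \eqref{change} and continuity, $x$ and $y$ are first integrals as well.

For fixed $t\ne0$, the map $(\zeta,w)$ sends $\Hs$ diffeomorphically onto the level $\rho=c\log|t|-|t|^{-2}$. This value has positive derivative with respect to $|t|$, so $(\zeta,w)$ is a submersion. Along $t=0$ we have
\begin{equation}\label{dxdy}
dx=2i\,d\bar a+(s-i|a|^2)\,dt,\qquad dy=dt,
\end{equation}
so $(x,y)$ is a submersion near $t=0$.

The group $\Gamma$ acts on $(\zeta,w)$ by \eqref{action}, and changing the branch of $\log t$ translates $\zeta$. Together with \eqref{change}, this shows that all changes of transverse coordinates are holomorphic off $t=0$. They are smooth, so the Cauchy--Riemann equations extend across $t=0$.

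On $t=0$ the field is $-2\,\partial/\partial s$. A leaf in this set lifts to a line whose stabilizer in $\Gamma$ is generated by $s\mapsto s+1$. By \eqref{xy}, this element acts as $(x,y)\mapsto(x+y,y)$. This proves (1).

If $t\neq0$, then $t$ first returns to its initial value at time $2\pi/|t|^2$, and $\log t$ has increased by $2\pi i$. Since $w$ and $\zeta$ are constant, $a$ has also returned and $s$ has increased by $2\pi c$. This proves (2).
\end{proof}

\begin{proof}[Proof of the Complement to Theorem~B]
Take $Y$ and $\Gamma$ as in Lemma~\ref{AH}, and take $c=0$. The map $((a,s),t)\mapsto((\zeta,w),t/|t|)$ induces a real-analytic diffeomorphism
$$
N\times\C^*\longrightarrow\{v\in Y:\|v\|>1\}\times S^1,\qquad \|v\|=e^{2\pi/|t|^2}.
$$
Use it to glue $N\times\C$ to $Y\times S^1$. The resulting manifold $M$ is $Y\times S^1$ with a copy of $N$ added at $\|v\|=\infty$, so it is Hausdorff and connected. It is compact, being the union of $\{|t|\le1\}$ and $\{\|v\|\le e^{2\pi}\}$.

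On the overlap, the transversely holomorphic flow of Proposition~\ref{model} agrees with the one defined by the projection $Y\times S^1\to Y$. We obtain a periodic flow on $M$. By Proposition~\ref{model}, it has the required holonomy and its leaves have unbounded lengths.

Let $u$ be a meromorphic first integral, that is, a function which is locally meromorphic in the transverse coordinates. Near a generic point of $\Hs\times\{0\}$, write $u=\sum_{k\ge k_0}u_k(x)y^k$. If $u_k$ were the first non-constant coefficient, then $u(x+y,y)-u(x,y)$ would start with $u_k'(x)y^{k+1}\ne0$. Hence $u$ is a Laurent series in $y$ with constant coefficients. By analytic continuation, it is the same series all along $\Hs\times\{0\}$. Invariance under an element $(a,s)\in\Gamma$ with $a\neq0$ now gives $u(y/(1+ay))=u(y)$. If $k$ were the least non-zero index with $u_k\ne0$, the difference of the two sides would start with $-kau_ky^{k+1}$. Thus $u$ is constant.
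\end{proof}

\section{Theorems~A and~B}

Theorem~A follows from Theorem~B by taking $S=\C P^2$, $\Lb=\calO(1)$, $d=3$ and any smooth cubic $E$. Indeed, $E\cdot E=9$, and the circle bundle of $\calO(-1)$ is the Hopf fibration $S^5\to\C P^2$.

The difficulty in Theorem~B is that a neighborhood of $E$ in $S$ need not be isomorphic to a neighborhood in the normal bundle. It is overcome by choosing a diffeomorphism $\Xi$ that approaches $N$ exponentially fast. The discrepancy between the two complex structures then vanishes to infinite order.

\begin{proof}[Proof of Theorem~B]
Let $Q$ be the complement of the zero section in $\Lb^{-1}$. The given section of $\Lb^d$ is a holomorphic function $f$ on $Q$, homogeneous of degree $d$ along the fibres. The bundle $\Lb^{-1}|_E$ has degree $-E\cdot E/d<0$, so Lemma~\ref{AH} identifies $\{f=0\}$ with $\Gamma\backslash\C^2$.

Extend the norm $e^{-2\pi\rho}$ to a smooth Hermitian norm on $\Lb^{-1}$, and realize $M\subset Q$ as its unit bundle. Then $N=\Gamma\backslash\{\rho=0\}$. We identify it with $\Gamma\backslash\Hs$ by
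$$
(z,w)=(a,s)\cdot(0,0)=(i|a|^2+s,\;a).
$$
The circle action on $N$ becomes the action of the centre.

Choose a smooth retraction $r$ of a neighborhood of $N$ onto $N$ that commutes with the circle action. Since $f$ vanishes transversally along $N$, the map $(r,f)$ identifies a smaller neighborhood with $N\times\Delta$, where $\Delta=\{|f|<\delta\}$. Set $c=1/(2\pi d)$. Regard $z$ and $w$ as multivalued functions on $N\times\Delta$ by means of $r$. The element $e^{2\pi i\tau}$ of the circle acts by $(z,w,f)\mapsto(z+\tau,w,e^{2\pi id\tau}f)$. Hence, off $N$, the fibres of $\pi$ are locally the level curves of
\begin{equation}\label{old}
(z+ic\log f,\;w).
\end{equation}

Let $\beta$ be a smooth function with compact support in $\Delta$, equal to $1$ near $0$. Let $\lambda$ be an increasing diffeomorphism of $(0,\delta)$ which is the identity near $\delta$ and satisfies $\lambda(\xi)=\xi e^{-2\pi d/\xi^2}$ near $0$. Define
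$$
\Xi(\Gamma g,t)=\Bigl(\Gamma g\,\bigl(\beta(t)/t,\,0\bigr),\;\lambda(|t|)\frac{t}{|t|}\Bigr).
$$
This is a diffeomorphism of $N\times\Delta^*$, and it extends by the identity to $M\setminus N$.

For $g=(a,s)$ and small $t$, we have $g\,(1/t,0)\cdot(0,0)=g\cdot(i/|t|^2,1/t)$ and $f\circ\Xi=te^{-2\pi d/|t|^2}$. Therefore
\begin{gather*}
z\circ\Xi=\frac{i}{|t|^2}+\frac{2i\bar a}{t}+i|a|^2+s,\qquad w\circ\Xi=a+\frac1t,\\
ic\log (f\circ\Xi)=ic\log t-\frac{i}{|t|^2}.
\end{gather*}
Thus $\Xi$ pulls the pair \eqref{old} back to the pair \eqref{zetaw}. Near $N$, the fibres of $\pi\circ\Xi$ are therefore the orbits of $X_c$. By Proposition~\ref{model}, they extend to a smooth periodic flow $\fol$ on $M$, with the stated leaves, smooth holonomy and lengths.

It remains to extend the transverse holomorphic structure. Let $\A=\pi^*T^{*1,0}S$. On $N\times\Delta^*$, the forms
$$
\alpha_1=dw,\qquad \alpha_2=dz-2i\bar w\,dw+ic\,\frac{df}{f}
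$$
are single-valued, by \eqref{action}.

\vspace{0.1cm}

\noindent {\it Claim 1}. After shrinking $\Delta$, there are smooth $1$-forms $\varepsilon_1,\varepsilon_2$ on $N\times\Delta$, with zero pull-back to $N$, such that each $\alpha_j+\varepsilon_j$ is a section of $\A$ off $N$.

\noindent {\it Proof of Claim 1}. Near a point of $E$, extend $w$ to a holomorphic function $\tilde w$ on $S$. The function $e^{2\pi iz}$ is a local non-vanishing section of $\Lb|_E$. Extend it to a local holomorphic section $e^{2\pi i\tilde z}$ of $\Lb$. Then $\tilde w$ and the branches of $\tilde z+ic\log f$ are holomorphic functions on $Q$ that are locally constant along the fibres. So, on $M$, the forms
$$
d\tilde w,\qquad d\tilde z-2i\bar w\,d\tilde w+ic\,\frac{df}{f}
$$
are sections of $\A$. They differ from $\alpha_1$ and $\alpha_2$ by $d(\tilde w-w)$ and $d(\tilde z-z)-2i\bar w\,d(\tilde w-w)$. These differences are smooth across $N$ and pull back to zero on $N$. A partition of unity gives the claim.\qed

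\vspace{0.1cm}

Call a smooth function or form defined for $t\ne0$ {\it moderate} if each derivative of its coefficients is $O(|t|^{-k})$ for some $k$, locally uniformly along $N$. Call it {\it flat} if each derivative is $O(|t|^k)$ for every $k$. A flat form extends smoothly by zero, and its product with a moderate function is flat.

\vspace{0.1cm}

\noindent {\it Claim 2}. The forms $\Xi^*\varepsilon_j$ are flat.

\noindent {\it Proof of Claim 2}. The forms $da$, $d\bar a$, $\eta=ds+2\im(\bar a\,da)$, $df$, $d\bar f$ are a global coframe of $N\times\Delta$. Put $b=1/t$. For small $t$,
$$
\Xi^*da=da+db,\qquad \Xi^*\eta=\eta+4\im(\bar b\,da)+2\im(\bar b\,db),
$$
and $f\circ\Xi$ is flat. By the chain rule and compactness of $N$, the pull-back by $\Xi$ of any smooth function or form on $N\times\Delta$ is moderate. Since $\varepsilon_j$ pulls back to zero on $N$, it can be written as $f\theta+\bar f\theta'+u\,df+u'\,d\bar f$ with $\theta,\theta',u,u'$ smooth. Each term has flat pull-back.\qed

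\vspace{0.1cm}

Work now near a point of $\Hs\times\{0\}$, with the functions \eqref{zetaw} and \eqref{xy}. We have $dw=\Xi^*\alpha_1$ and $d\zeta=\Xi^*\alpha_2+2i\bar w\,\Xi^*\alpha_1$. Then \eqref{change} gives
$$
dx=y\,\Xi^*\alpha_2+(2i\bar wy+icy^2-xy)\,\Xi^*\alpha_1,\qquad dy=-y^2\,\Xi^*\alpha_1 .
$$
All the coefficients are moderate. Replacing $\alpha_j$ by $\alpha_j+\varepsilon_j$ and using the two claims, we find sections of $\Xi^*\A$ of the form
$$
\theta_1=dx+(\text{flat}),\qquad \theta_2=dy+(\text{flat}).
$$
They extend smoothly across $N$. By \eqref{dxdy}, the forms $\theta_1,\theta_2,\bar\theta_1,\bar\theta_2$ are independent along $N$. Hence $\Xi^*\A$ extends, necessarily in a unique way, to a smooth rank-two bundle on $M$ which meets its conjugate trivially. The identities $d\theta_j\wedge\theta_1\wedge\theta_2=0$ and $\theta_j(X_c)=0$ hold off $N$, and thus everywhere. By Theorem~\ref{nirenberg}, this bundle is a transverse holomorphic structure for $\fol$.
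\end{proof}

\begin{obs}
On $N$ the transverse coordinate is $x=2i\bar a$, so the surgery replaces $E$ by its complex conjugate curve. This curve is the space of leaves with infinite holonomy. Consequently, non-isomorphic cubics give non-isomorphic transversely holomorphic flows on $S^5$.
\end{obs}

\section{Virtual periods and unstable hypersurfaces}

From now on, $\fol$ is an arbitrary periodic transversely holomorphic flow on a closed connected $5$-manifold $M$. Choose a smooth non-vanishing vector field $X$ directing $\fol$, with flow $\varphi^\tau$. Let $P(p)$ be the least period of $p$, and let $h_p\in\Diff(\C^2,0)$ be the first return map on a small transversal at $p$.

The eigenvalues of $Dh_p$ have modulus one, since otherwise a stable or unstable manifold would contain non-closed orbits. Let $m(p)$ be the least common multiple of the orders of those eigenvalues that are roots of unity, with $m(p)=1$ if there are none. Put
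$$
F_p=h_p^{m(p)},\qquad T(p)=m(p)P(p).
$$
The number $T(p)$ is a virtual period in the sense of \cite{CMY}. The first assertion of the next lemma is a variant of a statement in \cite{Ri2}, see also \cite{LR}.

\begin{lemma}\label{local}
\begin{enumerate}
\item For every $k\ge1$, we have $\Fix(h_p^k)\subset\Fix(F_p)$ as germs.
\item If $p'\in\Fix(F_p)$ is close to $p$, then $F_{p'}$ is the germ of $F_p$ at $p'$, and $T(p')$ is the time taken by $m(p)$ returns. The derivatives of $F_p$ at $p$ and at $p'$ have the same eigenvalues.
\item If $p_n\to p$ and $P(p_n)$ is bounded, then $T(p_n)\to T(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $m=m(p)$. The map $h_p$ induces an automorphism of finite order of the analytic germ $\Fix(h_p^k)$. Its eigenvalues on the Zariski tangent space are roots of unity and are eigenvalues of $Dh_p$. Hence its $m$-th power has finite order and trivial linear part. By averaging, this power is the identity. This proves (1).

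Let $j$ divide $m$. At every point of $\Fix(h_p^j)$, the eigenvalues of $Dh_p^j$ have modulus one. Its determinant and trace are therefore holomorphic functions on this set satisfying $|\det|=1$ and ${\rm tr}=\det\cdot\,\overline{\rm tr}$. So they are constant near $p$. Now let $j$ be the least period of $p'$ under $h_p$. Then $h_{p'}$ is the germ of $h_p^j$ at $p'$, and its eigenvalues are the $j$-th powers of those of $Dh_p$. Thus $m(p')=m/j$, which gives (2).

In (3), we may assume that the $p_n$ lie on the transversal at $p$. For large $n$ they are periodic points of $h_p$ with bounded periods, so (1) and (2) apply.
\end{proof}

Let $\Sigma\subset M\times\R$ be the graph of $T$. We think of $\Sigma$ as $M$ with a finer, second countable topology. Lemma~\ref{local} has the following consequences.
\begin{itemize}
\item The sets $\{T\le C\}$ are closed in $M$, and the two topologies agree on them. Also, $T$ is bounded if and only if $P$ is.
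\item Near $p$, the space $\Sigma$ is the product of $\Fix(F_p)$ with an interval.
\item The eigenvalues of $DF_p$ are locally constant on $\Sigma$.
\item The set $\Sigma'$ of points with $F_p\neq{\rm id}$, that is, with infinite holonomy, is open and closed in $\Sigma$.
\end{itemize}

The formula $\theta\cdot p=\varphi^{\theta T(p)}(p)$ defines a continuous action of $S^1=\R/\Z$ on $\Sigma$, with finite isotropy groups. The quotient $\Sigma'/S^1$ is a complex space of dimension at most one. It is locally the quotient of $\Fix(F_p)$ by the finite group induced by $h_p$.

\begin{defi}
An {\it unstable hypersurface} is the preimage $V\subset M$ of a compact irreducible component of dimension one of $\Sigma'/S^1$. It is {\it quasi-unipotent} if $DF_p$ is unipotent for $p\in V$.
\end{defi}

Such a set $V$ meets small transversals in analytic curves. Their reduced equations define a line bundle $\calO(V)$ on $M$. We also have the bundle $\K$ of transverse $(2,0)$-forms. The transition functions of these bundles are locally constant along the leaves, so $\varphi^\tau$ lifts to them. The lift of $\varphi^{T(p)}$ acts on the fibre over $p$ by a scalar, which we call the {\it multiplier} at $p$.

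\begin{lemma}\label{multiplier}
The multiplier of $\K$ is $(\det DF_p)^{-1}$, which is locally constant on $\Sigma$. If $V$ is quasi-unipotent, then the multiplier of $\calO(V)$ is $1$ at every point.
\end{lemma}

\begin{proof}
The first assertion is clear. Off $V$, the bundle $\calO(V)$ has an invariant non-vanishing section. At $p\in V$, let $u$ be a reduced transverse equation of $V$. The multiplier is the value at $p$ of the unit $(u\circ F_p)/u$, or its inverse. This value is the eigenvalue by which $DF_p$ acts on the lowest homogeneous part of $u$. It equals $1$ because $DF_p$ is unipotent.
\end{proof}

We use \v{C}ech cohomology with rational coefficients. Suppose that a torus $G$ acts with finite isotropy groups on a compact connected metric space $B$. Then $H^*_G(B)=H^*(B/G)$, and the Borel construction gives an exact sequence
\begin{equation}\label{borel}
H^1(B)\longrightarrow H^1(G)\longrightarrow H^2(B/G).
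\end{equation}
The first arrow is pull-back by an orbit map. The second sends a character to the equivariant Chern class of the associated line bundle.

In particular, a compact connected invariant set $Z\subset\Sigma'$ has an Euler class $e\in H^2(Z/S^1)$. If one of the line bundles above has multiplier $1$ along $Z$, it is $S^1$-equivariant over $Z$ and has a Chern class in $H^2(Z/S^1)$. For quasi-unipotent unstable hypersurfaces $V,V'$, we define the rational numbers
$$
e\cdot V,\qquad \K\cdot V,\qquad V'\cdot V
$$
by evaluating the Euler class and the Chern classes of $\K$ and $\calO(V')$ on the fundamental class of the curve $V/S^1$. These are the numbers in Theorem~C.

\begin{lemma}\label{H2}
A compact invariant set $Z\subset\Sigma'$ contains finitely many unstable hypersurfaces $V_1,\dots,V_r$. Evaluation on the curves $V_i/S^1$ is an isomorphism $H^2(Z/S^1)\to\Q^r$.
\end{lemma}

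\begin{proof}
The compact set $Z/S^1$ meets finitely many irreducible components of $\Sigma'/S^1$ and contains finitely many of its singular or isolated points. Removing these points does not change the compactly supported cohomology in degree two. What remains is a closed subset of a finite disjoint union of connected oriented surfaces. A closed subset of such a surface has $H^2_c=\Q$ if it is the whole surface, and $H^2_c=0$ otherwise.
\end{proof}

\begin{obs}
In Theorem~B, the only unstable hypersurface is $N$. By \eqref{dxdy}, the bundles $\calO(N)^{-1}$ and $\K$ are trivialized along $N$ by the invariant forms $dt$ and $d\bar a\wedge dt$. Thus $N\cdot N=\K\cdot N=0$, while $e\cdot N\neq0$. Note that the surgery has changed the self-intersection from $E\cdot E>0$ to zero.
\end{obs}

\section{Proof of Theorem~C}

An {\it invariant continuum} is a non-empty compact connected union of leaves in $M$. If $T$ is bounded on an invariant continuum $Z$, then $Z$ is also compact and connected in $\Sigma$. We call such a $Z$ {\it exceptional} if it contains quasi-unipotent unstable hypersurfaces $V_1,\dots,V_r$ supporting a divisor $D$ with the three properties displayed in Theorem~C.

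\begin{prop}\label{comparison}
Let $Z$ be an invariant continuum on which $T$ is bounded and which is not exceptional. Then there are an open neighborhood $U$ of $Z$ in $M$ and a constant $C$ such that
$$
\sup_AT\le C\inf_AT
$$
for every invariant continuum $A\subset U$.
\end{prop}

We first deduce the theorem. Two classical facts about a metric continuum $A$ will be needed, see \cite[Chapter V]{Na}. The boundary bumping theorem says that, if $O$ is a non-empty proper open subset of $A$, then every component of $\overline O$ meets the boundary of $O$. Sierpi\'nski's theorem says that a partition of $A$ into countably many closed sets has only one non-empty member.

\begin{proof}[Proof of Theorem~C]
Suppose that there is no exceptional continuum. Consider the invariant continua on which $T$ is unbounded. The manifold $M$ is one of them. The intersection $Z$ of a chain of them is again one of them. Indeed, if $T$ were bounded on $Z$, some member of the chain would lie in the neighborhood given by Proposition~\ref{comparison}, and $T$ would be bounded on that member. By Zorn's lemma, there is a minimal invariant continuum $A$ on which $T$ is unbounded.

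Let $A_1$ be the set of points of $A$ at which $T|_A$ is not locally bounded. It is compact, invariant and non-empty. Baire's theorem, applied to the closed sets $A\cap\{T\le k\}$, shows that $A_1\ne A$. By minimality, $T$ is bounded on each connected component of $A_1$, so Proposition~\ref{comparison} applies to each component.

A component of the compact set $A_1$ has a basis of open and closed neighborhoods in $A_1$. We can therefore split $A_1$ into finitely many disjoint compact sets, each contained in one of the neighborhoods given by the proposition. Enlarge these sets to open sets $U_1,\dots,U_n$ whose closures are disjoint, lie in the same neighborhoods, and do not cover $A$. Let $C$ be the largest of the corresponding constants.

The function $T$ is bounded, say by $T_0$, on the compact set $A\setminus\bigcup U_i$. The union $A'$ of the leaves meeting this set is compact and disjoint from $A_1$, and $T\le T_0$ on it. Thus $O=A\setminus A'$ is a non-empty proper open invariant subset of $A$, contained in $\bigcup U_i$. Each component of $\overline O$ is an invariant continuum contained in some $\overline{U_i}$, and it meets $A'$ by boundary bumping. Hence $T\le CT_0$ on $\overline O$. So $T$ is bounded on $A$, a contradiction.

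There is therefore an exceptional continuum $Z$, which proves the first assertion. If all the germs $\Fix(F_p)$ are smooth, then every unstable hypersurface is a smooth $3$-manifold, open and closed in $\Sigma$. Hence $Z$ is a single hypersurface $V$, with $V\cdot V=\K\cdot V=0$ and $e\cdot V\ne0$. By adjunction, the canonical bundle of the orbifold $V/S^1$ has degree $\K\cdot V+V\cdot V=0$. Thus $V$ is a Seifert manifold with Euclidean base and non-zero Euler number, so it has Nil geometry \cite{Sc}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{comparison}]
If $Z$ is disjoint from $\Sigma'$, then $T$ is continuous and positive near $Z$ by Lemma~\ref{local}, and the statement is clear. Otherwise $Z\subset\Sigma'$, and the eigenvalues of $DF_p$ are constant along $Z$. Let $V_1,\dots,V_r$ be the unstable hypersurfaces contained in $Z$.

We shall choose $k\ge0$ line bundles among those in Lemma~\ref{multiplier}. Given this choice, let $B\to M$ be the fibre product of their circle bundles of real directions. It is a principal bundle under the $k$-torus $\T^k$, and $X$ lifts to a $\T^k$-invariant vector field $\widetilde X$ on $B$. The return map at time $T(p)$ on the fibre over $p$ is an element of $\T^k$ which is locally constant on $\Sigma$.

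\vspace{0.1cm}

\noindent {\it Claim}. The bundles can be chosen so that the following holds. The action of $\T^k$ on $B|_Z$ extends to an action of $G=S^1\times\T^k$ with finite isotropy groups. The flow of $T\widetilde X$ is the one-parameter subgroup generated by a vector $v=(1,\vartheta)$ in the Lie algebra of $G$. Some class in $H^1(B|_Z)$ induces a linear form $\ell\in H^1(G)$ with $\ell(v)>0$.

\noindent {\it Proof of the Claim}. If $r=0$, take $k=0$. Then $H^2(Z/S^1)=0$ by Lemma~\ref{H2}, and \eqref{borel} provides the class.

Suppose that $r\ge1$ and that $DF_p$ is unipotent along $Z$. Take the bundles $\calO(V_1),\dots,\calO(V_r)$ and $\K$. Their multipliers along $Z$ equal $1$, so $T\widetilde X$ generates a circle action and $v=(1,0)$. As $Z$ is not exceptional, every rational combination of the curves $V_i/S^1$ annihilated by the Chern classes of these bundles is also annihilated by $e$. By Lemma~\ref{H2}, $e$ is a linear combination of these Chern classes. This relation is an element $\ell$ of the kernel of $H^1(G)\to H^2(Z/S^1)$ with $\ell(v)=1$. By \eqref{borel}, it comes from $H^1(B|_Z)$.

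Finally, suppose that $r\ge1$ and that $DF_p$ is not unipotent. Since there is a curve of fixed points, the eigenvalues are $1$ and a number of modulus one that is not a root of unity. Then $DF_p-{\rm id}$ has rank one, so $\Fix(F_p)$ is contained in a smooth curve. It follows that $V_1$ is open in $\Sigma$, and hence $Z=V_1$. Take the single bundle $\K$. Its multiplier along $Z$ is a constant $e^{2\pi i\vartheta}$ with $\vartheta$ irrational. Subtracting $\vartheta$ times the generator of $\T^1$ from $T\widetilde X$, we obtain a circle action. This defines the action of $G=S^1\times\T^1$, with $v=(1,\vartheta)$. The map $H^1(G)=\Q^2\to H^2(Z/S^1)=\Q$ has a non-zero element $\ell$ in its kernel. Since $\vartheta$ is irrational, $\ell(v)\ne0$. After a change of sign if necessary, \eqref{borel} again provides the class.\qed

\vspace{0.1cm}

By continuity of \v{C}ech cohomology, this class is represented by a smooth closed $1$-form $\alpha$ on $B|_W$, for some open neighborhood $W$ of $Z$ in $M$. By averaging, we may assume that $\alpha$ is $\T^k$-invariant. Its values on the generators of $\T^k$ are then locally constant, and $\psi=\alpha(\widetilde X)$ is a function on $W$. For a point $p$ whose leaf lies in $W$, set
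$$
I(p)=\int_0^{T(p)}\psi(\varphi^\tau(p))\,d\tau .
$$
These points form an open subset of $\Sigma$, on which $I$ is locally constant. Indeed, the lifted orbit segment of duration $T(p)$ can be closed up by a path in the fibre, given by a locally fixed path in $\T^k$. The resulting loop varies continuously with $p\in\Sigma$, so the integral of $\alpha$ over it is locally constant. The integral over the added path is locally constant too.

On $Z$ we have $I=\ell(v)>0$. Since $T$ is bounded on $Z$, the average
$$
\psi_0=\frac1{\tau_0}\int_0^{\tau_0}\psi\circ\varphi^\tau\,d\tau
$$
is positive on $Z$ for large $\tau_0$. Choose an open neighborhood $U\subset W$ of $Z$ on which $\psi_0$ is defined and satisfies $C_0^{-1}\le\psi_0\le C_0$. The functions $\psi$ and $\psi_0$ have the same integral over a closed orbit. Hence
\begin{equation}\label{IT}
C_0^{-1}\,T(p)\le I(p)\le C_0\,T(p)
\end{equation}
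whenever the leaf of $p$ lies in $U$.

Now let $A\subset U$ be an invariant continuum. Since $\Sigma$ is second countable, $I$ takes countably many values on $A$. Each level set of $I|_A$ is closed in $M$. Indeed, $T$ is bounded on it by \eqref{IT}, so a sequence in it that converges in $M$ also converges in $\Sigma$, by Lemma~\ref{local}. By Sierpi\'nski's theorem, $I$ is constant on $A$. Then \eqref{IT} gives $\sup_AT\le C_0^2\inf_AT$, as required.
\end{proof}

\end{document}
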